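\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\LL}{\mathbf{\Lambda}}
\newcommand{\Abf}{\mathbf{A}}
\newcommand{\Ibf}{\mathbf{I}}
\newcommand{\Lbf}{\mathbf{L}}
\newcommand{\Nbf}{\mathbf{N}}
\newcommand{\Tbf}{\mathbf{T}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
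\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\im}{Im}

\title{The Torelli and Nielsen realization problems\\ for K3 categories of cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kuznetsov component of a smooth cubic fourfold is a K3 category, and it comes with a Hodge structure on a lattice of signature $(4,20)$. The derived Torelli problem asks whether this Hodge structure determines the category. This was known for generic members of Noether--Lefschetz loci, and for categories that come from twisted K3 surfaces. We prove it for all cubic fourfolds, in a strong form: a Hodge isometry that matches the central charges of two stability conditions in the distinguished components is induced by a unique equivalence that matches the stability conditions.

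We then determine which finite groups $G$ of Hodge isometries are realized by autoequivalences preserving such a stability condition. As in the theorem of Farb and Looijenga on Ricci-flat K3 surfaces, the obstruction is a $(-2)$-vector in a negative definite lattice $\Lbf_G$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\subset\Pb^5$ be a smooth complex cubic fourfold. Its \emph{Kuznetsov component} \cite{Ku} is the category
\[
\Ac_X:=\{E\in D^b(X)\ :\ \RHom(\Oc_X(k),E)=0\text{ for }k=-1,0,1\}.
\]
It is indecomposable and has Serre functor $[2]$, just like the derived category of a K3 surface, although for most $X$ no such surface is present. Addington and Thomas \cite{AT} attached to $\Ac_X$ an even unimodular lattice $\LL_X$ of signature $(4,20)$ with a Hodge structure of K3 type.

In this paper an \emph{equivalence} $\Ac_X\to\Ac_{X'}$ is always one of Fourier--Mukai type, taken up to isomorphism. Every equivalence induces a Hodge isometry $\LL_X\to\LL_{X'}$ \cite[\S3]{H2}. There are two basic questions in the opposite direction. The first goes back to Huybrechts \cite{H2}; see also \cite{MS}.

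\bigskip\noindent
{\bf Derived Torelli:} If $\LL_X$ and $\LL_{X'}$ are Hodge isometric, are $\Ac_X$ and $\Ac_{X'}$ equivalent?

\medskip\noindent
{\bf Derived Nielsen Realization:} Which finite groups of Hodge isometries of $\LL_X$ lift to groups of autoequivalences of $\Ac_X$ that preserve a stability condition?

\bigskip
Farb and Looijenga \cite{FL} answered the analogue of the second question for Ricci-flat metrics on a K3 surface. They look for an invariant positive definite subspace that is perpendicular to no $(-2)$-vector. The Torelli theorem then lifts each isometry, and its uniqueness clause makes the lifts into a group.

We follow the same plan for $\Ac_X$, with stability conditions in place of metrics. Most of the work lies in proving the Torelli theorem that the plan requires (Theorem~\ref{thm:torelli}). This answers the first question (Corollary~\ref{cor:torelli}). It also answers the second, for stability conditions in the distinguished component (Theorem~\ref{thm:nielsen}).

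\subsection{Positive planes and $(-2)$-vectors}

Let $\Nbf_X\subset\LL_X$ be the lattice of Hodge classes. It is the numerical Groth\-en\-dieck group of $\Ac_X$ \cite[Thm.~29.2]{BL+}, and $\chi(E,F)=-[E]\cdot[F]$. It has signature $(2,\operatorname{rk}\Nbf_X-2)$ and contains a canonical copy of the root lattice $\Abf_2$.

The vectors $\Omega\in\Nbf_X\otimes\Cb$ whose real and imaginary parts span a positive definite plane form an open set with two components. Let $\Db_X$ be the component that contains the central charges $Z(a)=\Omega\cdot a$ of the stability conditions constructed in \cite{BLMS}. Let $\Db_X^\circ\subset\Db_X$ consist of the $\Omega$ that are perpendicular to no $(-2)$-vector of $\Nbf_X$. By \cite[Thm.~29.1]{BL+}, those stability conditions lie in a connected component $\Stab^\dagger(X)$ of the stability manifold of $\Ac_X$ for which
\begin{equation}\label{eq:cover}
\Stab^\dagger(X)\to\Db_X^\circ,\qquad\sigma\mapsto\Omega_\sigma,
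\end{equation}
is a covering map. The group $\Cb$ acts freely on $\Stab^\dagger(X)$, lifting scalar multiplication, and $2\Zb\subset\Cb$ acts by even shifts.

Call a Hodge isometry $\LL_X\to\LL_{X'}$ \emph{oriented} if it takes $\Db_X$ to $\Db_{X'}$. Write $\Orth^+(X)$ for the group of oriented Hodge isometries of $\LL_X$.

Let $G\subset\Orth^+(X)$ be finite. By Cartan's fixed point theorem it preserves some positive definite plane $\Pi\subset\Nbf_X\otimes\Rb$, on which it acts by rotations. Orthogonal projection from one such plane to another is an isomorphism, so the representation $\Pi$ depends only on $G$. Let $\Ibf_G\subset\Nbf_X\otimes\Rb$ be the sum of the irreducible subrepresentations that are isomorphic to a summand of $\Pi$. The next definition is taken over from \cite{FL}.

\begin{definition}[{\bf The lattice \boldmath$\Lbf_G$}]
Put $\Lbf_G:=\Ibf_G^\perp\cap\Nbf_X$. This lattice is negative definite.
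\end{definition}

\subsection{The derived Torelli theorem}

Our main result is the following.

\begin{theorem}[{\bf Strong derived Torelli}]\label{thm:torelli}
Let $X$ and $X'$ be smooth cubic fourfolds, and let $\sigma\in\Stab^\dagger(X)$ and $\sigma'\in\Stab^\dagger(X')$. Let $\psi:\LL_X\to\LL_{X'}$ be a Hodge isometry with $\psi(\Omega_\sigma)=\Omega_{\sigma'}$. Then there is a unique equivalence $\Ac_X\to\Ac_{X'}$ that induces $\psi$ and takes $\sigma$ to $\sigma'$.
\end{theorem}

\begin{corollary}[{\bf The Hodge structure determines the category}]\label{cor:torelli}
The categories $\Ac_X$ and $\Ac_{X'}$ are equivalent if and only if $\LL_X$ and $\LL_{X'}$ are Hodge isometric. Moreover, every oriented Hodge isometry is induced by an equivalence.
\end{corollary}

Here is a consequence whose hypothesis is purely classical.

\begin{corollary}[{\bf Birational Fano varieties}]\label{cor:fano}
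If the Fano varieties of lines of $X$ and $X'$ are birational, then $\Ac_X$ and $\Ac_{X'}$ are equivalent.
\end{corollary}

\subsection{Realizing finite groups}

\begin{theorem}[{\bf Derived Nielsen Realization}]\label{thm:nielsen}
Let $X$ be a smooth cubic fourfold and let $G\subset\Orth^+(X)$ be finite.
\begin{enumerate}
\item There is a lift of $G$ to $\Aut(\Ac_X)/\Zb[2]$ that fixes a point of $\Stab^\dagger(X)/\Cb$ precisely when $\Lbf_G$ has no $(-2)$-vector.
\item There is a lift of $G$ to $\Aut(\Ac_X)$ that fixes a point of $\Stab^\dagger(X)$ precisely when $\Lbf_G$ has no $(-2)$-vector and $G$ acts trivially on $\Pi$.
\end{enumerate}
\end{theorem}

\subsection{Concluding remarks}

\para{Methods} The proof of Theorem~\ref{thm:torelli} has the shape of the proof of Burns and Rapoport for K3 surfaces \cite{BR}. We deform $(X,X',\psi)$ until the categories become those of twisted K3 surfaces, lift $\psi$ there, and return along a curve. The difficulty is to show that the equivalence has a limit.

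A positive plane that avoids the $(-2)$-vectors gives stability conditions along the whole curve. These polarize the moduli spaces of stable objects, so the induced isomorphisms of moduli spaces have limits. The cubic itself sits in one of these spaces, and this supplies a candidate for the limiting kernel.

The new step is to compare the $\Ext^1$ bundles on the two sides. Their projectivizations map, injectively on fibers, to yet another moduli space. This keeps the comparison map from dropping rank in the limit (Lemma~\ref{lem:compare}).

\para{Relation to other work} Huybrechts \cite[Thm.~1.5]{H2} proved the first assertion of Corollary~\ref{cor:torelli} when $\Nbf_X=\Abf_2$, and for generic members of the Hassett divisors. His deformation argument builds on \cite{AT}. It gives an equivalence over an unspecified Zariski open subset of the locus where $\psi$ stays Hodge.

Bayer, Lahoz, Macr\`i, Nuer, Perry and Stellari \cite{BL+} showed that $\Ac_X$ comes from a twisted K3 surface whenever $\Nbf_X$ has a nonzero isotropic vector. That case then follows from the theorem of Huybrechts and Stellari \cite{HS}. The idea of reaching a special fiber through relative moduli spaces is from \cite{BL+}. There the moduli space is a surface, and its universal family is already an equivalence. No such surface exists when $\Nbf_X$ is anisotropic, and to our knowledge the problem was open in that case.

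For derived categories of K3 surfaces, stabilizers of stability conditions were described in terms of lattices by Huybrechts \cite{H1}. Categorical Nielsen problems were formulated by Fan and Lai \cite{FaL}, who solved them for K3 surfaces of Picard number one. Their version starts from a finite group of autoequivalences rather than of isometries, and we do not settle it here.

\begin{question}
Does every finite subgroup of $\Aut(\Ac_X)$ fix a point of $\Stab^\dagger(X)$?
\end{question}

\section{Realization from the Torelli theorem}\label{sec:two}

In this section we derive the other results of the introduction from Theorem~\ref{thm:torelli}. We then record the known facts that enter its proof.

\subsection{Proofs of the realization theorem and the corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:nielsen}]
The group $G$ has an eigenvector in $\Db_X\cap(\Pi\otimes\Cb)$, with character $\beta$, say. Let $V\subset\Nbf_X\otimes\Cb$ be the full $\beta$-eigenspace. Then $\Ibf_G\otimes\Cb=V+\overline V$, and so $V^\perp\cap\Nbf_X=\Lbf_G$. Since $\Nbf_X$ is countable, the nonempty open subset $V\cap\Db_X$ of $V$ contains an $\Omega$ with $\Omega^\perp\cap\Nbf_X=\Lbf_G$.

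Suppose that $\Lbf_G$ has no $(-2)$-vector. Then $\Omega=\Omega_\sigma$ for some $\sigma\in\Stab^\dagger(X)$. For $g\in G$, the $\Cb$-orbit of $\sigma$ contains a point $\sigma_g$ over $g\Omega$, unique up to even shift. Theorem~\ref{thm:torelli} gives an autoequivalence $\Phi_g$ that induces $g$ and takes $\sigma$ to $\sigma_g$. Up to even shift, $\Phi_g$ is the only lift of $g$ that preserves the $\Cb$-orbit of $\sigma$. Hence $g\mapsto\Phi_g$ is a homomorphism to $\Aut(\Ac_X)/\Zb[2]$. If $\beta$ is trivial we take $\sigma_g=\sigma$, and get a homomorphism to $\Aut(\Ac_X)$.

Conversely, suppose that a lift of $G$ preserves the $\Cb$-orbit of $\sigma$. The positive plane of $\Omega_\sigma$ is then $G$-invariant, so it lies in $\Ibf_G$. Thus $\Lbf_G\subset\Omega_\sigma^\perp$ has no $(-2)$-vector. If $\sigma$ is itself fixed, then that plane is fixed pointwise.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torelli}]
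An oriented Hodge isometry takes $\Db_X^\circ$ to $\Db_{X'}^\circ$, so Theorem~\ref{thm:torelli} applies to it. Any other Hodge isometry becomes oriented when composed with the reflection in a vector of square $2$ in $\Abf_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fano}]
The second cohomology of the Fano variety of $X$ is Hodge isometric to $\lambda^\perp\subset\LL_X$, for a vector $\lambda\in\Abf_2$ of square $2$ \cite{Ad}. A birational map of hyperk\"ahler manifolds induces a Hodge isometry on $H^2$. The discriminant group of $\lambda^\perp$ has order two, so this isometry extends to $\LL_X\to\LL_{X'}$. Now apply Corollary~\ref{cor:torelli}.
\end{proof}

\subsection{Moduli spaces, families and points}

\para{Notation} Let $\pr:D^b(X)\to\Ac_X$ be the left adjoint of the inclusion. Its kernel is generated by $\Oc_X(-1)$, $\Oc_X$ and $\Oc_X(1)$.(\footnote{The papers \cite{BLMS,LPZ} use the middle term of the decomposition $\langle\Oc_X(-1),\mathcal{K}u(X),\Oc_X,\Oc_X(1)\rangle$. We identify it with $\Ac_X$ by mutation through $\Oc_X(-1)$. This also identifies the two projection functors.}) For $x\in X$ put $P_x:=\pr(\Oc_x)$. The class $v:=[P_x]$ lies in $\Abf_2$ and has $v^2=6$.

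We write $\Sc_\sigma(I)$ for the category of objects whose Harder--Narasimhan factors have phases in $I$. For primitive $a\in\Nbf_X$ we say that $\sigma$ is \emph{$a$-generic} if every $\sigma$-semistable object of class $a$ is stable. This holds on a dense open subset of $\Stab^\dagger(X)$.

\begin{proposition}[{\bf Moduli spaces}; {\cite[Thm.~29.2]{BL+}, \cite{BM}}]\label{prop:moduli}
Let $a\in\Nbf_X$ be primitive with $a^2>0$, and let $\sigma\in\Stab^\dagger(X)$ be $a$-generic. The stable objects of class $a$ and of a fixed phase form a connected projective hyperk\"ahler manifold $M_\sigma(a)$ of $K3^{[n]}$-type and of dimension $a^2+2$. The Mukai homomorphism identifies $a^\perp\subset\LL_X$ with $H^2(M_\sigma(a);\Zb)$, and it takes $\im(-\Omega_\sigma/Z(a))$ to an ample class.
\end{proposition}

The last assertion holds because this class is nef for every nearby stability condition \cite{BM}, and the classes so obtained fill an open subset of the real N\'eron--Severi space.

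\begin{proposition}[{\bf Families}; {\cite[\S\S20--22, 26, 30, 31]{BL+}}]\label{prop:families}
Let $\Xc\to S$ be a family of smooth cubic fourfolds over a smooth connected quasi-projective variety. Let $0\in S$, and assume that monodromy fixes $\Nbf_{X_0}$ pointwise. Then every $\sigma_0$ in a dense open subset of $\Stab^\dagger(X_0)$ extends to a stability condition $(\sigma_s)$ over an \'etale neighborhood of $0$, with $\sigma_s\in\Stab^\dagger(X_s)$ and $\Omega_{\sigma_s}$ constant. Furthermore:
\begin{enumerate}
\item In a family of objects, being stable of a given phase is an open condition.
\item Let $a\in\Nbf_{X_0}$ be primitive with $a^2>0$, and let $\sigma_0$ be $a$-generic. Over a Zariski neighborhood of $0$ every $\sigma_s$ is $a$-generic, and the stack of stable objects of class $a$ is a $\mathbb{G}_m$-gerbe over a smooth and proper algebraic space.
\end{enumerate}
\end{proposition}

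\begin{proposition}[{\bf Equivalences deform}; {\cite[\S5]{H2}, after \cite{AT}}]\label{prop:deform}
Let $\Xc$ and $\Xc'$ be families of smooth cubic fourfolds over a smooth base, and let $\psi$ be an isometry between the variations of Hodge structure $(\LL_{X_s})$ and $(\LL_{X'_s})$. Then an equivalence $\Ac_{X_b}\to\Ac_{X'_b}$ that induces $\psi_b$ extends to a relative equivalence over an \'etale neighborhood of $b$.
\end{proposition}

\begin{proposition}[{\bf Points are stable}; {\cite[Thm.~1.2]{LPZ}, \cite{AL}}]\label{prop:points}
Suppose that $X$ contains no plane. Then the $P_x$ are pairwise non-isomorphic. There is a nonempty open subset of $\Stab^\dagger(X)$ on which they are all stable of the same phase.
\end{proposition}

In the references these objects appear, up to shift, as the projections of the twisted cubics with an embedded point at $x$. They make up the copy of $X$ in the Lehn--Lehn--Sorger--van Straten eightfold. Openness follows from the local finiteness of walls \cite[\S9]{Br2}.

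\begin{remark}\label{rem:move}
To prove Theorem~\ref{thm:torelli} we may move $\sigma$ along any path, provided that we move $\sigma'$ along the lift of the corresponding path in $\Db_{X'}^\circ$. Indeed, \eqref{eq:cover} is a covering. So an equivalence that induces $\psi$ and matches the two paths at one time matches them at all times.
\end{remark}

\subsection{The isotropic case}

The following is a combination of known results. We include the argument because we need to keep track of the stability conditions.

\begin{proposition}\label{prop:isotropic}
Theorem~\ref{thm:torelli} holds if $\Nbf_X$ contains a nonzero isotropic vector.
\end{proposition}

\begin{proof}
Let $u\in\Nbf_X$ be primitive and isotropic. By Remark~\ref{rem:move} we may take $\sigma$ to be $u$-generic and $\sigma'$ to be $\psi(u)$-generic. The stable objects of class $u$ then form a K3 surface $Y$, and the twisted universal family gives an equivalence $D^b(Y,\alpha)\cong\Ac_X$ \cite[\S\S32--33]{BL+}. In the same way $D^b(Y',\alpha')\cong\Ac_{X'}$.

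Under these identifications all skyscraper sheaves are stable, and we may arrange that their phase is the same on both sides. Such a stability condition is determined by its central charge and by that phase. Up to $\mathrm{GL}_2^+(\Rb)$, the central charge is $\exp(B+i\omega)$ with $\omega$ ample \cite[\S10]{Br2}, \cite[\S3.1]{HMS}.

So the Hodge isometry that $\psi$ induces on $u^\perp/\Zb u=H^2(Y;\Zb)$ takes an ample class to an ample class. It therefore comes from an isomorphism $Y\cong Y'$. What remains of $\psi$ is a change of $B$-field by an integral class. This is induced by an equivalence of categories of twisted sheaves that fixes all skyscraper sheaves \cite{HS}. The composite induces $\psi$, and by the previous paragraph it takes $\sigma$ to $\sigma'$.

Finally, an autoequivalence that fixes $\sigma$ and acts trivially on $\LL_X$ permutes the skyscraper sheaves. It is therefore an automorphism of $Y$ followed by tensoring with a line bundle. Both act trivially on cohomology, so both are trivial.
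\end{proof}

A plane in $X$ gives a nonzero isotropic vector in $\Nbf_X$ \cite{Ku}. \emph{From now on we therefore assume that $X$ contains no plane.}

\section{Stability conditions for which points are stable}

This section concerns a single cubic $X$. We first prove the uniqueness part of Theorem~\ref{thm:torelli}. We then single out a class of objects whose extensions by the $P_x$ are stable.

\subsection{Two uniqueness statements}

The second step of the next proof is a variant of an argument of Fu, Li and Zhao \cite{FLZ}.

\begin{lemma}[{\bf Points determine the stability condition}]\label{lem:stabunique}
Let $\sigma_1,\sigma_2$ be locally finite stability conditions on $\Ac_X$ with the same central charge. If every $P_x$ is stable of phase $0$ for both, then $\sigma_1=\sigma_2$.
\end{lemma}

\begin{proof}
Write $\Sc_j$ for $\Sc_{\sigma_j}$. Let $n\in\Zb$ and $A\in\Sc_j(\le n)$. Then for all but finitely many $x$,
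\begin{equation}\label{eq:vanish}
\Hom(P_x,A[i])=0\quad\text{for all }i\le-n.
\end{equation}
For $i<-n$ this follows from the phases. For $i=-n$, a nonzero map makes $P_x$ one of the finitely many stable factors of $A[-n]$.

\medskip\noindent
\emph{Step 1: $\Sc_1(\le1)\subset\Sc_2(\le2)$, and likewise with the indices exchanged.}

\medskip
Suppose that this fails for $A\in\Sc_1(\le1)$. Then for some $n\ge2$ there is a triangle $B\to A\to A'$ with $0\ne B\in\Sc_2(n,n+1]$ and $A'\in\Sc_2(\le n)$. Serre duality gives $\Hom(P_x,B[i])=0$ for $i\ge2-n$. For $i\le1-n$ we use the exact sequence
\[
\Hom(P_x,A'[i-1])\to\Hom(P_x,B[i])\to\Hom(P_x,A[i]).
\]
By \eqref{eq:vanish}, its outer terms vanish for all but finitely many $x$. Since $\RHom(P_x,B)=\RHom(\Oc_x,B)$, the complex $B$ has finite support. But $\RHom(\Oc_X,B)=0$, so $B=0$, a contradiction.

\medskip\noindent
\emph{Step 2: The hearts agree.}

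\medskip
Let $A\in\Sc_1(\le1)$. By Step 1 there is a triangle $B[1]\to A\to A'$ with $B\in\Sc_2(0,1]$ and $A'\in\Sc_2(\le1)$. Again by Step 1 we have $A'[-1]\in\Sc_1(\le1)$, and so $B[1]\in\Sc_1(\le1)$.

Taking left orthogonals in Step 1 and shifting gives $\Sc_2(>1)\subset\Sc_1(>0)$. Hence $B[1]\in\Sc_1(0,1]$. If $B$ were nonzero, both $Z(B)$ and $-Z(B)$ would have argument in $(0,\pi]$. So $B=0$, and $\Sc_1(\le1)\subset\Sc_2(\le1)$. By symmetry the two t-structures coincide.
\end{proof}

\begin{lemma}[{\bf Uniqueness of the lift}]\label{lem:liftunique}
Let $\Phi\in\Aut(\Ac_X)$ act trivially on $\LL_X$ and fix a point of $\Stab^\dagger(X)$. Then $\Phi$ is the identity.
\end{lemma}

\begin{proof}
As a deck transformation of \eqref{eq:cover} with a fixed point, $\Phi$ fixes all of $\Stab^\dagger(X)$. Choose a $v$-generic $\sigma$ for which the $P_x$ are stable. Then $\Phi$ induces an automorphism of $M_\sigma(v)$ that is trivial on $H^2$. On a manifold of $K3^{[n]}$-type such an automorphism is the identity \cite{Be}, \cite[Thm.~2.1]{HT}.

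The kernels of $\pr$ and $\Phi\circ\pr$ are thus two families of stable objects, parametrized by $X$, with the same classifying map. They differ by a line bundle $\Oc_X(m)$, so that $\Phi\circ\pr\cong\pr(-\otimes\Oc_X(m))$. It follows that $\pr\Oc_X(m+k)=0$ for $k=-1,0,1$. Any four distinct line bundles on $X$ have linearly independent Chern characters, so $m=0$.
\end{proof}

\subsection{Minimal objects}

Throughout this subsection $\sigma\in\Stab^\dagger(X)$ is $v$-generic and satisfies
\begin{equation}\label{eq:normal}
Z(v)\in\Rb_{>0},\qquad\im Z(\Nbf_X)=\Zb.
\end{equation}
We use only that $v$ is primitive with $v^2=6$. The results will therefore also apply to $\psi(v)$ on $X'$.

Call $E$ \emph{minimal} if it is semistable of phase in $(0,1)$ and $\im Z(E)=1$. A stable factor with phase in $(0,1)$ contributes at least $1$ to $\im Z$. So minimal objects are stable, and $\sigma$ is $a$-generic whenever $\im Z(a)=1$. For the same reason, an object $F\in\Sc_\sigma[0,1]$ with $\im Z(F)=1$ is minimal as soon as $\Hom(F,A)=\Hom(A[1],F)=0$ for every stable $A$ of phase $0$.

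If $E$ is minimal and $P$ is stable of phase $0$, then $\Ext^i(E,P)=0$ for $i\ne1,2$. Moreover,
\begin{equation}\label{eq:ext}
\Ext^2(E,P)=\Hom(P,E)^*,\qquad\dim\Ext^1(E,P)=[E]\cdot[P]+\dim\Hom(P,E).
\end{equation}
Lemmas like the next one are familiar from Yoshioka's work on sheaves of minimal degree \cite{Y}.

\begin{lemma}\label{lem:minimal}
Let $E$ be minimal and let $P$ be stable of phase $0$.
\begin{enumerate}
\item If $0\ne\xi\in\Ext^1(E,P)$, then the extension $P\to F_\xi\to E$ is minimal.
\item The cone of a nonzero map $P\to E$ is minimal.
\item If $\Hom(P,E)=0$, then the isomorphism class of $F_\xi$ determines $\xi$ up to a scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be stable of phase $0$.

(1) We have $F_\xi\in\Sc_\sigma[0,1)$. Since $\Hom(E,A)=0$, a nonzero map $F_\xi\to A$ is nonzero on $P$. It is then an isomorphism on $P$, and the extension splits.

(2) The cone $F$ lies in $\Sc_\sigma(0,1]$. Since $\Hom(A[1],E)=0$, a nonzero map $A[1]\to F$ induces an isomorphism $A[1]\to P[1]$. The map $P\to E$ is then zero.

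(3) The space $\Hom(P,F_\xi)$ is one-dimensional, so $F_\xi$ determines the triangle. The automorphisms of $P$ and of $E$ are scalars.
\end{proof}

\begin{lemma}[{\bf A class without jumps}]\label{lem:nojump}
Let $w_0\in\Nbf_X$ satisfy $\im Z(w_0)=1$, and put $w_k:=w_0+kv$. For all large $k$, there is a dense open set of $E\in M_\sigma(w_k)$ such that $\Hom(P,E)=0$ for every $P\in M_\sigma(v)$.
\end{lemma}

\begin{proof}
We consider only those $k$ for which $w_{k-1}^2>0$ and $v\cdot w_{k-1}>0$. Put $d_k:=w_k^2+2$ and $r_k:=v\cdot w_k$, so that $d_k-d_{k-1}=r_{k-1}+r_k$. Let $I_k$ be the space of triples $(P,E,[s])$ with $P\in M_\sigma(v)$, $E\in M_\sigma(w_k)$ and $[s]\in\Pb\Hom(P,E)$. It suffices to show that $\dim I_k<d_k$ for large $k$.

By Lemma~\ref{lem:minimal}, $I_k$ is the image of the space of triples $(P,E_1,[\xi])$ with $E_1\in M_\sigma(w_{k-1})$ and $[\xi]\in\Pb\Ext^1(E_1,P)$. Let $Y_h$ be the locus of pairs $(P,E_1)$ with $\dim\Hom(P,E_1)=h$. By \eqref{eq:ext}, the triples over $Y_h$ form a space of dimension $\dim Y_h+h-1+r_{k-1}$.

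Now $\dim Y_0\le8+d_{k-1}$, while $\dim Y_h+h-1\le\dim I_{k-1}$ for $h\ge1$. Therefore
\[
\dim I_k-d_k\le\max(7,\ \dim I_{k-1}-d_{k-1})-r_k.
\]
Since $r_k\to\infty$, the left side is eventually negative.
\end{proof}

\section{Limits of equivalences}\label{sec:limit}

This section contains the main step: under suitable hypotheses, an equivalence over a punctured curve extends across the puncture.

Let $(C,0)$ be a smooth connected pointed curve, and put $C^\circ:=C\smallsetminus\{0\}$. Let $\Xc$ and $\Xc'$ be families of smooth cubic fourfolds over $C$, with fibers $X$ and $X'$ over $0$. Assume that no fiber of $\Xc$ contains a plane. Let $\psi$ be an isometry between the two variations of Hodge structure; we use it to identify the lattices. Let $\sigma,\sigma'$ be stability conditions over $C$ as in Proposition~\ref{prop:families}, with the same central charge $Z$. We make the following assumptions.
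\begin{enumerate}
\item[(a)] We have $Z(\Nbf_X)\subset\Qb(i)$, and \eqref{eq:normal} holds. For every $x\in\Xc$ the object $P_x$ is stable of phase $0$.
\item[(b)] We are given $w\in\Nbf_X$ with $\im Z(w)=1$, $w^2>0$ and $v\cdot w>0$, which satisfies the conclusion of Lemma~\ref{lem:nojump} on both $X$ and $X'$.
\item[(c)] For $a\in\{v,w,w+v,w+2v\}$, all fibers of $\sigma$ and $\sigma'$ are $a$-generic. We write $M(a)$ and $M'(a)$ for the resulting smooth and proper moduli spaces over $C$.
\item[(d)] There is a relative equivalence $\Phi^\circ$ over $C^\circ$ that induces $\psi$. For each of these four classes it takes stable objects to stable objects of the same phase, and so does its inverse.
\end{enumerate}

\begin{theorem}[{\bf The limit exists}]\label{thm:limit}
There is an equivalence $\Ac_X\to\Ac_{X'}$ that induces $\psi$ and takes $\sigma_0$ to $\sigma'_0$.
\end{theorem}

The conclusion concerns only the fibers over $0$. So during the proof we may shrink $C$ around $0$, or replace it by a finite cover, and we do so without further comment. Let $t$ be a function on $C$ with divisor $\{0\}$.

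\subsection{The limiting kernel}

\begin{lemma}\label{lem:MM}
For each class $a$ in (c), the isomorphism of moduli spaces over $C^\circ$ defined by $\Phi^\circ$ extends to an isomorphism $f_a:M(a)\to M'(a)$.
\end{lemma}

\begin{proof}
The class $\im(-\Omega/Z(a))$ is constant and rational. By Proposition~\ref{prop:moduli}, a multiple of it defines relatively ample line bundles on $M(a)$ and $M'(a)$. The isomorphism over $C^\circ$ respects these polarizations, because $\Phi^\circ$ induces $\psi$.

Matsusaka and Mumford \cite[Thm.~2]{MM} proved that a polarized isomorphism between the generic fibers of two smooth projective families over a discrete valuation ring extends, provided that the special fibers are not ruled. Hyperk\"ahler manifolds are not ruled.
\end{proof}

Let $P$ be the kernel of the relative projection functor. It is a family of stable objects parametrized by $\Xc$, with fibers $P_x$. It therefore defines a morphism $j:\Xc\to M(v)$.

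Pull back the gerbe on $M'(v)$ along $f_v\circ j$. Over $\Xc\smallsetminus X$ this gerbe has the section $\Phi^\circ(P)$. Since $\Xc$ is regular, its Brauer group injects into that of $\Xc\smallsetminus X$, and line bundles extend from $\Xc\smallsetminus X$ to $\Xc$. So this section extends.

We obtain a perfect complex $Q$ on $\Xc\times_C\Xc'$ whose fibers $Q_x=f_v(P_x)$ are $\sigma'$-stable of phase $0$. The $Q_x$ in any one fiber are pairwise non-isomorphic. Let $\Psi$ be the relative functor with kernel $Q$. It takes values in the Kuznetsov component of $\Xc'$, and it equals $\Phi^\circ\circ\pr$ over $C^\circ$. Write $\Psi_0:D^b(X)\to\Ac_{X'}$ for its special fiber. At this stage we do not know that $\Psi_0$ factors through $\pr$.

\subsection{Comparing the extension bundles}

For a minimal object $E\in\Ac_X$, put $J(E):=\{x\in X:\Hom(P_x,E)\ne0\}$. For a minimal object $E'\in\Ac_{X'}$, define $J(E')\subset X$ in the same way, using the $Q_x$.

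\begin{lemma}[{\bf No loss of rank}]\label{lem:compare}
Let $a\in\{w,w+v\}$. Let $E\in\Ac_X$ be minimal of class $a$, and put $E':=f_a(E)$. Suppose that $J(E)$ and $J(E')$ are finite.
\begin{enumerate}
\item For every $L\in D^b(X)$ we have $\RHom(E',\Psi_0L)\cong\RHom(E,\pr L)$.
\item If $x\notin J(E)\cup J(E')$, then $f_{a+v}$ takes each nonsplit extension of $E$ by $P_x$ to an extension of $E'$ by $Q_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The proof has three steps.

\medskip\noindent
\emph{Step 1: Two complexes on $\Xc$.}

\medskip
Since $M(a)\to C$ is smooth, we may choose a section through $E$. This section and its image under $f_a$ are represented by families $(E_c)$ and $(E'_c)$ over $C$. We may assume that $\Phi^\circ$ takes the first family to the second over $C^\circ$.

Let $\Hc$ and $\Hc'$ be the relative $\RHom$ complexes on $\Xc$ whose derived fibers at $x\in X_c$ are
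\[
\RHom(E_c,P_x)[1]\qquad\text{and}\qquad\RHom(E'_c,Q_x)[1].
\]
Both are perfect of amplitude $[0,1]$. The equivalence $\Phi^\circ$ gives an isomorphism $\gamma:\Hc\to\Hc'$ over $\Xc\smallsetminus X$.

Let $U\subset\Xc$ be the open set where both complexes are vector bundles in degree $0$. By \eqref{eq:ext}, its complement meets $X$ in the finite set $J(E)\cup J(E')$. As $\Xc\to C$ is proper, we may assume that $\dim(\Xc\smallsetminus U)\le1$.

Multiply $\gamma$ by the power of $t$ that makes it regular on $U$ and not identically zero on $U\cap X$.

\medskip\noindent
\emph{Step 2: $\gamma$ is an isomorphism on $U$.}

\medskip
Let $\Pb$ and $\Pb'$ be the bundles of lines in $\Hc|_U$ and $\Hc'|_U$. A point of $\Pb$ is a nonzero extension class up to scalar. By Lemma~\ref{lem:minimal}(1) and the openness of stability, forming the extension defines a morphism $e$ to $M(a+v)$ on a neighborhood of the fiber of $\Pb$ over $0$. In the same way we get $e'$ on a neighborhood of the fiber of $\Pb'$ over $0$.

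Since $\Phi^\circ$ is exact, the identity
\begin{equation}\label{eq:square}
f_{a+v}(e[\xi])=e'[\gamma\xi]
\end{equation}
holds on a dense open subset of $\Pb$. As $M'(a+v)$ is separated, it holds wherever both sides are defined. In particular it holds for all $x\in U\cap X$ and $\xi\in\Ext^1(E,P_x)$ with $\gamma_x\xi\ne0$.

Choose such $x$ and $\xi$, and suppose that $0\ne\eta\in\ker\gamma_x$. Then $\xi$ and $\xi+\eta$ are not proportional, and they have the same image under $\gamma_x$. Since $f_{a+v}$ is injective, \eqref{eq:square} gives $F_\xi\cong F_{\xi+\eta}$. This contradicts Lemma~\ref{lem:minimal}(3).

So $\det\gamma$ does not vanish identically on the irreducible divisor $U\cap X$. It has no zeros off that divisor, and hence has none at all. Assertion (2) now follows from \eqref{eq:square}.

\medskip\noindent
\emph{Step 3: $\gamma$ extends to $\Xc$.}

\medskip
The derived dual of $\Hc$ is locally a complex of two vector bundles in degrees $-1$ and $0$, whose differential is injective on the fibers over $U$. So it is a sheaf of projective dimension at most one, locally free outside codimension four. On a smooth variety such a sheaf is reflexive. The same is true of the dual of $\Hc'$.

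An isomorphism of reflexive sheaves on $U$ extends to $\Xc$. Hence $\Hc\cong\Hc'$. By base change and the projection formula,
\[
\RHom(E,\pr L)[1]\cong R\Gamma(X,\Hc|_X\otimes L)\cong R\Gamma(X,\Hc'|_X\otimes L)\cong\RHom(E',\Psi_0L)[1].\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:kills}
We have $\Psi_0\Oc_X(k)=0$ for $k=-1,0,1$.
\end{proposition}

\begin{proof}
Put $T:=\Psi_0\Oc_X(k)$. The fiber of $M(w)$ over $0$ is irreducible. So by (b) it contains an object $E$ such that $J(E)$ and $J(E')$ are both empty, where $E'=f_w(E)$.

Fix $y\in X$, and let $F$ be a nonsplit extension of $E$ by $P_y$. One exists because $v\cdot w>0$. By Lemma~\ref{lem:compare}(2), the object $F':=f_{w+v}(F)$ sits in a triangle
\[
Q_y\to F'\to E'.
\]
For $x\in X$ we have $\Hom(P_x,F)=\Hom(P_x,P_y)$ and $\Hom(Q_x,F')=\Hom(Q_x,Q_y)$. Hence $J(F)=J(F')=\{y\}$.

Lemma~\ref{lem:compare}(1) therefore applies to both $E$ and $F$. Since $\pr\Oc_X(k)=0$, it gives $\RHom(E',T)=\RHom(F',T)=0$. The triangle then gives $\RHom(Q_y,T)=0$.

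Let $\Psi_0^!$ be the right adjoint of $\Psi_0$. We have shown that $\RHom(\Oc_y,\Psi_0^!T)=0$ for every $y\in X$, so $\Psi_0^!T=0$. Thus $\Hom(T,T)=\Hom(\Oc_X(k),\Psi_0^!T)=0$.
\end{proof}

\subsection{The limit is an equivalence}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Proposition~\ref{prop:kills}, the complexes $\Psi\Oc_\Xc(k)$ for $k=-1,0,1$ vanish on every fiber, so they are zero. Hence $\Psi\cong\Phi\circ\pr$, where $\Phi$ is the restriction of $\Psi$ to the relative Kuznetsov component. The functor $\Phi$ extends $\Phi^\circ$ and takes the family $P$ to the family $Q$. Its special fiber $\Phi_0$ induces $\psi$, by continuity.

On $\Xc\times_C\Xc$ the functor $\Phi$ defines a map $\mu$ of perfect complexes, with fibers
\[
\mu_{x,y}:\RHom(P_x,P_y)\to\RHom(Q_x,Q_y).
\]
It is an isomorphism over $C^\circ$. We show that it is an isomorphism everywhere.

\medskip\noindent
\emph{Step 1: $\mu_{x,x}$ is an isomorphism for $x\in X$.}

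\medskip
The objects of $M(v)$ that $\Phi$ takes to $\sigma'$-stable objects of phase $0$ form an open subset, and this subset contains $P_x$. On it $\Phi$ defines a morphism to $M'(v)$. That morphism agrees with $f_v$ over $C^\circ$, and so agrees with $f_v$ wherever it is defined.

The map $\Ext^1(P_x,P_x)\to\Ext^1(Q_x,Q_x)$ is therefore the derivative of $f_v$ along the special fiber, and so is bijective. By Serre duality the one-dimensional space $\Ext^2$ is spanned by products of classes in $\Ext^1$. So $\mu_{x,x}$ is bijective in degree $2$ as well. In degree $0$ it takes the identity to the identity.

\medskip\noindent
\emph{Step 2: $\mu_{x,y}$ is an isomorphism for $x\ne y$.}

\medskip
Non-isomorphic stable objects of the same phase have only an $\Ext^1$ between them. So off the diagonal $\mu$ is, up to shift, a map between vector bundles of equal rank. The zero locus of its determinant is a divisor contained in the special fiber, which is irreducible. By Step 1 the cone of $\mu$ vanishes on a neighborhood of the diagonal of $X$. So this divisor is empty.

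\medskip\noindent
\emph{Step 3: Conclusion.}

\medskip
The $P_x$ form a spanning class of $\Ac_X$, by adjunction and Serre duality. Hence $\Phi_0$ is fully faithful \cite[Thm.~2.3]{Br1}. Its image is admissible. As the Serre functor of $\Ac_{X'}$ is a shift, the image is an orthogonal summand. Since $\Ac_{X'}$ is indecomposable, $\Phi_0$ is an equivalence.

Finally, $\sigma_0$ and $\Phi_0^{-1}(\sigma'_0)$ have the same central charge, and every $P_x$ is stable of phase $0$ for both. They are equal by Lemma~\ref{lem:stabunique}.
\end{proof}

\section{Completing the proof of the Torelli theorem}

It remains to place an arbitrary $(X,X',\psi)$ in a family of the kind studied in Section~\ref{sec:limit}.

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
By Proposition~\ref{prop:isotropic} we may assume that $\Nbf_X$ is anisotropic. Then $X$ contains no plane, and uniqueness follows from Lemma~\ref{lem:liftunique}. We prove existence in three steps.

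\medskip\noindent
\emph{Step 1: A family over which $\psi$ stays Hodge.}

\medskip
Let $\Tbf:=\Nbf_X^\perp\subset\LL_X$, and let $D$ be the component of the period domain of $\Tbf$ that contains the period of $X$. Let $\Gamma$ be a sufficiently small congruence subgroup of $\Orth(\Tbf)$ preserving $D$. It acts on $\LL_X$, fixing $\Nbf_X$ pointwise, and $\Gamma\backslash D$ is a smooth quasi-projective variety.

Up to sign and Tate twist, $\Abf_2^\perp$ is the primitive cohomology of the cubic \cite{AT}. So the inclusions $\Tbf\subset\Abf_2^\perp\subset\LL_X$ and $\psi(\Tbf)\subset\Abf_2^\perp\subset\LL_{X'}$ define two morphisms from $\Gamma\backslash D$ to the period space of cubic fourfolds with level structure. By Voisin's Torelli theorem \cite{V}, the moduli space of cubics is Zariski open in that period space.

Pulling back the universal cubic along the two morphisms, we obtain families $\Xc$ and $\Xc'$ over a connected \'etale neighborhood $(S,0)$ of the period point in $\Gamma\backslash D$. Their fibers over $0$ are $X$ and $X'$. The monodromy fixes $\Nbf_X$, and $\psi$ extends to an isometry of the two variations of Hodge structure.

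The Hodge structures in $D$ with at least five independent Hodge classes in $\LL_X$ are dense. An indefinite lattice of rank at least five is isotropic, by Meyer's theorem. So every nonempty variety that is \'etale over $S$ has a point $b$ with $\Nbf_{X_b}$ isotropic.

\medskip\noindent
\emph{Step 2: The choice of stability conditions.}

\medskip
Using Remark~\ref{rem:move}, move $\sigma$ into the open set of Proposition~\ref{prop:points}. After a further small move, $\sigma$ and $\sigma'$ are $v$-generic, both lie in the dense open sets of Proposition~\ref{prop:families}, and $Z(\Nbf_X)\subset\Qb(i)$. Replace $S$ by an \'etale neighborhood of $0$ over which both extend.

Now act on both by an element of $\Cb$ that divides $Z$ by a suitable positive rational multiple of $Z(v)$. In this way we achieve \eqref{eq:normal}, with the $P_x$ of phase $0$. Lemma~\ref{lem:nojump}, applied to $X$ and to $X'$, provides a class $w$ as in (b).

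Shrink $S$ around $0$ so that no fiber of $\Xc$ contains a plane, and so that (a) and (c) hold over $S$. This is possible by Proposition~\ref{prop:families} and the properness of $\Xc\to S$.

\medskip\noindent
\emph{Step 3: An equivalence over a punctured curve.}

\medskip
Choose $b\in S$ with $\Nbf_{X_b}$ isotropic. Proposition~\ref{prop:isotropic} gives an equivalence $\Phi_b$ that induces $\psi_b$ and takes $\sigma_b$ to $\sigma'_b$. Let $C_1$ be the normalization of an irreducible curve in $S$ through $0$ and $b$. By Proposition~\ref{prop:deform}, $\Phi_b$ extends to a relative equivalence $\Phi^\circ$ over a connected \'etale neighborhood $C_2$ of a point of $C_1$ above $b$.

For each of the four classes in (c), consider the stable objects whose image under $\Phi^\circ$ is not stable of the same phase. They form a closed subset of the moduli space that misses the chosen fiber above $b$. The moduli space is proper over $C_2$, so this subset is empty once we remove finitely many points from $C_2$. We treat the inverse of $\Phi^\circ$ in the same way.

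Take the normalization of $C_1$ in the function field of $C_2$. Choose a point of it above $0\in S$, again denoted $0$, and a Zariski neighborhood $C$ of that point with $C\smallsetminus\{0\}\subset C_2$. Then (a)--(d) hold over $(C,0)$, and Theorem~\ref{thm:limit} gives the required equivalence.
\end{proof}

\end{document}
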